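\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dev}{dev}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Crystallization of quantizers and Gaussian codes\\ in dimensions 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $E_8$ and Leech lattices are conjectured to be the optimal quantizers in their dimensions, and they are the natural candidates for the optimal codes on the Gaussian channel. We prove that both lattices, and also $D_4$, are strict local minimizers of the quantization error and of the decoding error probability at every noise level. The competitors are periodic configurations, and the neighborhood does not depend on the period. For $E_8$ we find the sharp threshold of stability for a general increasing cost. The symmetries of the facets reduce the second variation to an interaction between neighbors, whose positivity follows from a sharp discrete Korn inequality. When the noise is small, we show that $E_8$ and the Leech lattice minimize the error probability globally, among all configurations of the same density.
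\end{abstract}

\section{Introduction}

We study two problems about the Voronoi cells of a point set of given density in $\R^n$. The \emph{quantizer problem} asks for cells of least mean second moment. The \emph{channel coding problem} asks for cells of greatest mean Gaussian measure, so that a point corrupted by noise is most likely to be decoded correctly. Together with packing and covering, these are the four basic problems of Conway and Sloane \cite[Ch.~1--3]{CS}.

In the plane, the hexagonal lattice solves all four. In dimensions 8 and 24, the packing problem is solved by $E_8$ and the Leech lattice. That solution rests on inequalities for pairs of points, whereas the moment of a Voronoi cell depends on all its neighbors at once. To our knowledge, the two lattices had not been proved to be local minimizers of the quantization error, even among lattices.

We settle the question of local optimality for both problems, and that of global optimality for the channel coding problem with small noise. Our starting point is the method that Ayd{\i}n and Iacobelli \cite{AI} applied to the body-centered cubic (BCC) lattice: write the second variation as a sum over neighbors, and determine each summand from the stabilizer of the neighbor.

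\subsection{Historical survey}

\paragraph{Optimal quantizers.}
Fejes T\'oth's moment theorem \cite{FT} shows that hexagons are optimal for every increasing cost. Gersho \cite{Ger} conjectured that optimal quantizers have asymptotically congruent cells in every dimension, and $D_4$, $E_8$ and the Leech lattice are the standard candidates in dimensions 4, 8 and 24 \cite{CS84,CS}. Among lattices, BCC is optimal for $n=3$ by Barnes and Sloane \cite{BS}; see \cite{BCR,Luo} for other exponents. Liu \cite{Liu} has recently proved that $D_4$ is the optimal lattice for $n=4$. The lattices of dimensions 8 and 24 satisfy the first-order condition of Zamir and Feder \cite{ZF} by symmetry, but so does $\Z^n$, which is not locally optimal for $n\ge2$ \cite{AA}.

\paragraph{Non-lattice perturbations.}
Ayd{\i}n and Iacobelli \cite{AI} proved that BCC is locally optimal in a continuum limit. Independently, Luo and Xie \cite{LX} proved its stability for the discrete energy, uniformly in the period. Both papers use a representation of the Hessian by bonds, which \cite{LX} traces to work of Ruscher, Baschnagel and Farago. Both also use that the BCC cell keeps its combinatorial type under perturbation. This fails for our three lattices.

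\paragraph{The Gaussian channel.}
The channel coding problem is posed in \cite[Ch.~3]{CS}, and for arbitrary infinite constellations in \cite{Pol}. For small noise, the exponential order of the error probability of a lattice is governed by its minimal distance. The packing theorems \cite{Via,CKMRV} therefore point to $E_8$ and the Leech lattice. By universal optimality \cite{Univ}, these lattices also minimize the union bound. This is only an upper bound for the error probability, so it does not exclude any competitor. We know of no earlier determination of the exact optimum in a dimension above two.

\paragraph{Comparison with related problems.}
Coulangeon and Sch\"urmann \cite{CoS} used spherical designs to prove local optimality of our three lattices for pair energies. For lattice covering, the Leech lattice is locally optimal and $E_8$ is not \cite{SV}. Some restriction on the cost is thus to be expected in dimension 8. The stability of the two packing theorems is studied in \cite{BRR}.

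\subsection{Setting, main results and outline}

\subsubsection{Costs and configurations}

For $n=4,8,24$, let $\Lambda$ be $\sqrt2D_4$, $\sqrt2E_8$ and the Leech lattice respectively. Its minimal distance is $2$. We write $v_0$ for its covolume and $R_j$ for its set of vectors of squared length $j$.

A \emph{cost} is a continuous function $\phi$ on $[0,\infty)$ which is $C^2$, with $\phi'>0$, on $(0,\infty)$. A \emph{periodic configuration} $X$ is a union of $N$ cosets of a lattice $\Gamma$ of covolume $\cV$. Its energy is
\[ E_\phi(X):=\frac1N\int_{\R^n/\Gamma}\phi\bigl(d(\xi,X)^2\bigr)\,d\xi. \]
It has the same density as $\Lambda$ when $\cV=Nv_0$. The cost $\phi(s)=s$ gives the quantization error. The cost $\phi_\sigma(s)=-(2\pi\sigma^2)^{-n/2}e^{-s/2\sigma^2}$ gives
\[ P_\sigma(X):=1+E_{\phi_\sigma}(X), \]
the mean error probability of nearest-point decoding under Gaussian noise with covariance $\sigma^2I$. All these costs are concave.

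\subsubsection{Local optimality}

Let $u\colon\Lambda\to\R^n$ be \emph{periodic}, that is, invariant under a sublattice of finite index. We denote averages by $\av$ and put
\[ D_lu(z):=u(z+l)-u(z),\qquad \norm{Du}^2:=\av_z\sum_{l\in R_4}|D_lu(z)|^2. \]
For a traceless symmetric matrix $S$ with Frobenius norm $\norm S$, let $X_{S,u}:=\{e^S(z+u(z)):z\in\Lambda\}$. Every site thus moves freely, and the period cell is deformed at constant volume.

\begin{theorem}\label{thm:local}
Let $n\in\{4,8,24\}$ and let $\phi$ be a concave cost. There exist $\delta_0,c>0$, independent of the period, such that
\[ E_\phi(X_{S,u})\ge E_\phi(\Lambda)+c\bigl(\norm S^2+\norm{Du}^2\bigr) \]
whenever $\norm S\le\delta_0$ and $|D_lu(z)|\le\delta_0$ for all $z\in\Lambda$, $l\in R_4$. This applies in particular to the quantization error, and to $P_\sigma$ for every $\sigma>0$.
\end{theorem}

For a general cost, let $F_l$ be the facet of the Voronoi cell of $0$ given by some $l\in R_4$, and set
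\[ \bar s(\phi):=\int_{F_l}|x|^2\phi'(|x|^2)\,dx\Big/\int_{F_l}\phi'(|x|^2)\,dx. \]

\begin{theorem}\label{thm:threshold}
For $n\in\{8,24\}$, the conclusion of Theorem~\ref{thm:local} holds for every cost with $\bar s(\phi)<2n/(n+1)$. If $n=8$ and $\bar s(\phi)>16/9$, then $S=0$ is a strict local maximum of $E_\phi(e^S\Lambda)$. In particular, there is $p_*\in(2,\infty)$ such that $E_8$ is locally optimal for the $p$th power of the distance when $0<p<p_*$, and is not when $p>p_*$.
\end{theorem}

The main ingredient is the following inequality. It bounds the whole discrete gradient by the stretching of the shortest bonds. We write $\hat l=l/|l|$.

\begin{theorem}\label{thm:korn}
For $n\in\{8,24\}$ and every periodic $u$,
\[ \av_z\sum_{l\in R_4}\bigl(\hat l\cdot D_lu(z)\bigr)^2\ge\frac1{n+2}\norm{Du}^2. \]
The constant is optimal.
\end{theorem}

The optimal constant matters. With it, the only bound we need on the size of the Leech cell is its covering radius, and none of its moments has to be computed.

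\subsubsection{Global optimality}

\begin{theorem}\label{thm:global}
Let $n\in\{8,24\}$. There is $\sigma_0>0$ such that, for $0<\sigma<\sigma_0$, every periodic configuration with $\cV=Nv_0$ satisfies $P_\sigma(X)\ge P_\sigma(\Lambda)$, with equality only if $X$ is isometric to $\Lambda$.

Moreover, let $X$ be any locally finite set with $\#(X\cap[-R,R]^n)\sim(2R)^n/v_0$ as $R\to\infty$. Then the mean error probability of the points of $X\cap[-R,R]^n$ has lower limit at least $P_\sigma(\Lambda)$.
\end{theorem}

The proof uses compactness and gives no value for $\sigma_0$. We do not prove global optimality for larger $\sigma$, nor Gersho's conjecture.

Section~\ref{sect:lat} collects facts about the lattices, and Section~\ref{sect:var} computes the variations of the energy. Theorem~\ref{thm:korn} is proved in Section~\ref{sect:korn}, Theorems~\ref{thm:local} and~\ref{thm:threshold} in Section~\ref{sect:local}, and Theorem~\ref{thm:global} in Section~\ref{sect:global}.

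\section{The lattices and their symmetry groups}\label{sect:lat}

\subsection{Facets and stabilizers}

Let $V$ be the Voronoi cell of $0$ and $F_l=V\cap(V+l)$. The set $F_l$ is symmetric about $l/2$. We use the following classical facts; see \cite[Ch.~4, 10, 14, 21, 23]{CS} and \cite{DGS,CoS}.

\begin{itemize}
\item[(L1)] The lattice $\Lambda$ is generated by $R_4$ and has covering radius $\sqrt2$. The facets of $V$ are the $F_l$ with $l\in\cN$, where $\cN=R_4$ for $n=4,8$ and $\cN=R_4\cup R_6$ for $n=24$.
\item[(L2)] The automorphism group is transitive on each shell $R_j\subset\cN$. The stabilizer of $l\in\cN$, which is $W(C_3)$, $W(E_7)$, $\mathrm{Co}_2$ or $\mathrm{Co}_3$, acts irreducibly on $l^\perp$. Hence every symmetric matrix that it fixes is a combination of $I$ and $ll^\top$.
\item[(L3)] Each of these shells is a spherical $4$-design and contains three vectors with sum zero.
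\item[(L4)] For $n=24$ and $l\in R_6$, there are $552$ vectors $a\in R_4$ with $l-a\in R_4$.
\end{itemize}

\subsection{Harmonic analysis on the minimal vectors}\label{sect:harm}

Let $(n,m)=(8,3)$ or $(24,5)$. The set $\Omega=\frac12R_4$ of unit vectors is a spherical $(2m+1)$-design, and $m+1$ inner products occur between its distinct points. We give it the uniform probability measure. For $j\le m$, let $H_j\subset L^2(\Omega)$ consist of the homogeneous harmonic polynomials of degree $j$. Let $H_{m+1}$ be the orthogonal complement of their sum. The dimensions are
\[ 1,8,35,112,84\qquad\text{and}\qquad 1,24,299,2576,17250,95680,80730. \]
The spaces of odd index make up half of the total dimension, so $H_{m+1}$ consists of even functions.

Write $x\sim y$ if $x\cdot y=\frac12$, and let $Aw(x)=\av_{y\sim x}w(y)$. By \cite[Sect.~7]{DGS}, the inner products define an association scheme on $\Omega$ with eigenspaces $H_0,\dots,H_{m+1}$. For $j\le m$, the eigenvalue $\lambda_j$ of $A$ on $H_j$ is the value at $\frac12$ of the normalized Gegenbauer polynomial:
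\begin{equation}\label{eq:rec}
\lambda_0=1,\quad\lambda_1=\tfrac12,\quad (j+n-2)\lambda_{j+1}=\tfrac12(2j+n-2)\lambda_j-j\lambda_{j-1}\quad(j<m).
\end{equation}
The last eigenvalue is determined by $\operatorname{Tr}A=0$.

Fix a unit vector $v$, and denote the function $x\mapsto v\cdot x$ by $v$ as well. Put $H_{-1}=H_{m+2}=0$.

\begin{lemma}\label{lem:ladder}
For $w\in H_j$ we have $vw=p+q$ with $p\in H_{j+1}$ and $q\in H_{j-1}$. If $j\le m-1$, then
\begin{equation}\label{eq:ladder}
\norm w^2=(2j+n)\norm p^2-(2j+n-4)\norm q^2.
\end{equation}
\end{lemma}
\begin{proof}
For $j\le m-1$, the polynomials $q=\partial_vw/(2j+n-2)$ and $p=vw-|x|^2q$ are harmonic. The cases $j=m,m+1$ follow because multiplication by $v$ is self-adjoint and reverses parity.

The norms in \eqref{eq:ladder} involve degree at most $2m$, so we may compute them on the whole sphere. There, the same decomposition applied to $vp$ gives $\norm p^2=\ip w{vp}=\ip w{\partial_vp}/(2j+n)$. Also
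\[ \partial_vp=w+(2j+n-4)vq-|x|^2\partial_vq, \]
so that $\ip w{\partial_vp}=\norm w^2+(2j+n-4)\norm q^2$.
\end{proof}

\section{Variations of the energy}\label{sect:var}

Changing $\phi$ on $[0,\frac12]$ adds the same constant to the energy of all small perturbations of $\Lambda$. We may therefore assume here that $\phi$ is $C^2$ up to $0$.

\subsection{Dependence of a cell on its neighbors}

Let $Y=(y_l)$ be a family of vectors indexed by the $l\in\Lambda$ with $0<|l|\le3$, and close to $Y_0=(l)$. Put
\[ V(Y):=\{x:2x\cdot y_l\le|y_l|^2\text{ for all }l\},\qquad F(Y):=\int_{V(Y)}\phi(|x|^2)\,dx. \]
By (L1), the cell $V(Y)$ lies in a ball of radius $\sqrt2+O(|Y-Y_0|)$ about $0$. Sites at distance more than $3$ therefore do not affect it. Let $F_l(Y)$ be its intersection with the bisector of $0$ and $y_l$. These bisectors are distinct, and the formula for a moving boundary gives
\begin{equation}\label{eq:grad}
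\nabla_{y_l}F(Y)=\frac1{|y_l|}\int_{F_l(Y)}\phi(|x|^2)(y_l-x)\,dx.
\end{equation}
The combinatorial type of $V(Y)$ varies, but this does not obstruct an expansion to second order.

\begin{lemma}\label{lem:taylor}
There are a linear form $\mathcal L$ and a quadratic form $\mathcal Q$ such that
\[ F(Y_0+W)=F(Y_0)+\mathcal L(W)+\mathcal Q(W)+o(|W|^2). \]
\end{lemma}
\begin{proof}
It suffices to show that \eqref{eq:grad} is differentiable at $Y_0$. If $l\notin\cN$, then $|l|^2=8$, and $F_l(Y_0+W)$ lies in a disc of radius $O(|W|^{1/2})$. Its measure is $O(|W|^{(n-1)/2})=o(|W|)$.

Next, every $(n-2)$-dimensional face of $V$ lies on exactly two bisectors. Otherwise its points would be equidistant from four lattice points on a circle. The radius of that circle is at least $\sqrt2$, since the four points are at mutual distance at least $2$. By (L1), the face would be a single point.

For $l\in\cN$, identify the moving bisector with a fixed hyperplane. Then $F_l(Y)$ is a polytope defined by inequalities that depend smoothly on $Y$. At $Y_0$, each of its facets comes from exactly one inequality. The integral of a $C^1$ function over such a polytope is differentiable at $Y_0$, again by the formula for a moving boundary.
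\end{proof}

\subsection{Second variation at the lattice}

Write the points of $F_l$ as $x=l/2+y$. By (L2) there are $a_l,\tau_l>0$, constant on each shell, such that
\begin{equation}\label{eq:tau}
a_l=\frac1{|l|}\int_{F_l}\phi'(|x|^2)\,dx,\qquad \frac1{|l|}\int_{F_l}\phi'(|x|^2)\,yy^\top dx=a_l\tau_l(I-\hat l\hat l^\top).
\end{equation}
This use of the stabilizers is taken from \cite{AI}. The derivation of \eqref{eq:hessu} below is parallel to the one in \cite{LX} for BCC and $\phi(s)=s$.

\begin{proposition}\label{prop:hess}
At $t=0$, the first derivatives of $E_\phi(X_{0,tu})$ and $E_\phi(X_{tS,0})$ vanish, and
\begin{align}
\frac{d^2}{dt^2}E_\phi(X_{0,tu})&=\av_z\sum_{l\in\cN}a_l\Bigl[\Bigl(\frac{|l|^2}4+\tau_l\Bigr)(\hat l\cdot D_lu)^2-\tau_l|D_lu|^2\Bigr],\label{eq:hessu}\\
\frac{d^2}{dt^2}E_\phi(X_{tS,0})&=\frac{2\norm S^2}{n(n+2)}\sum_{l\in\cN}a_l|l|^2\Bigl[\frac{|l|^2}4-(n+1)\tau_l\Bigr].\label{eq:hessS}
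\end{align}
\end{proposition}
\begin{proof}
In both cases $NE_\phi$ is the integral of $\phi(\min_zq_z)$ over a fixed torus, with $q_z=|x-z-tu(z)|^2$ or $q_z=|e^{tS}(x-z)|^2$. Its first derivative is the sum over the cells of the integrals of $\partial_t\phi(q_z)$. At $t=0$, the facet between $z$ and $z+l$ moves in the direction $\hat l$ with velocity $-(\dot q_z-\dot q_{z+l})/(2|l|)$. The second derivative is therefore
\begin{equation}\label{eq:general}
\sum_z\int_{z+V}\partial_t^2\phi(q_z)\,dx-\sum_z\sum_{l\in\cN}\frac1{4|l|}\int_{z+F_l}\phi'(q_z)(\dot q_z-\dot q_{z+l})^2\,dx,
\end{equation}
where the double sum counts every facet twice.

\emph{Displacements.} The first derivative vanishes because $V=-V$. Terms odd in $y$ integrate to zero on each facet. By the divergence theorem, the first sum in \eqref{eq:general} equals
\[ \sum_{z,l}a_l(l\cdot u(z))^2=\frac12\sum_{z,l}a_l\bigl[(l\cdot u(z))^2+(l\cdot u(z+l))^2\bigr]. \]
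Since $\dot q_z-\dot q_{z+l}=2y\cdot D_lu(z)-l\cdot(u(z)+u(z+l))$, the second sum equals
\[ \sum_{z,l}a_l\Bigl[\frac14\bigl(l\cdot(u(z)+u(z+l))\bigr)^2+\tau_l\bigl(|D_lu|^2-(\hat l\cdot D_lu)^2\bigr)\Bigr]. \]
Subtracting gives \eqref{eq:hessu}.

\emph{Strains.} Let $\psi(x)=\phi(|x|^2)$. The first derivative is
\[ \int_VSx\cdot\nabla\psi=\sum_{l\in\cN}\frac{l^\top Sl}{2|l|}\int_{F_l}\psi=0, \]
by $\operatorname{Tr}S=0$ and (L3). Moreover $\partial_t^2\phi(q_0)=(Sx\cdot\nabla)^2\psi=\operatorname{div}\bigl(2\phi'(|x|^2)(x^\top Sx)Sx\bigr)$. Put $\alpha=l^\top Sl$, $\beta=l^\top Sy$ and $\gamma=y^\top Sy$. On $F_l$ we have
\[ l\cdot Sx=\tfrac\alpha2+\beta,\qquad x^\top Sx=\tfrac\alpha4+\beta+\gamma,\qquad\dot q_0-\dot q_l=4\beta. \]
By \eqref{eq:tau}, the expression \eqref{eq:general} becomes
\[ \sum_l\frac1{|l|}\int_{F_l}\phi'(|x|^2)\Bigl(\frac{\alpha^2}4+\alpha\gamma-2\beta^2\Bigr)dx=\sum_la_l\Bigl[\Bigl(\frac14+\frac{\tau_l}{|l|^2}\Bigr)\alpha^2-2\tau_l|Sl|^2\Bigr]. \]
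On a $4$-design, the averages of $\alpha^2$ and $|Sl|^2$ are $2|l|^4\norm S^2/(n(n+2))$ and $|l|^2\norm S^2/n$. This gives \eqref{eq:hessS}.
\end{proof}

\section{Discrete Korn inequalities}\label{sect:korn}

Each summand of \eqref{eq:hessu} is indefinite. We need inequalities of the form
\begin{equation}\label{eq:korn}
\av_z\sum_{l\in R_j}(\hat l\cdot D_lu)^2\ge\kappa\av_z\sum_{l\in R_j}|D_lu|^2.
\end{equation}
Expand $u$ in characters, and split each coefficient into real and imaginary parts. Then \eqref{eq:korn} follows if, for all $k\in\R^n$ and all unit vectors $v$,
\begin{equation}\label{eq:symbol}
\sum_{l\in R_j}b_l\bigl[(\hat l\cdot v)^2-\kappa\bigr]\ge0,\qquad b_l:=|e^{ik\cdot l}-1|^2.
\end{equation}

\subsection{An estimate from triangles}

\begin{lemma}\label{lem:tri}
For every shell $R_j\subset\cN$, inequality \eqref{eq:korn} holds with $\kappa=1/(3n-2)$.
\end{lemma}
\begin{proof}
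Let $l_1+l_2+l_3=0$ in $R_j$, and let $\Pi$ be the orthogonal projection onto the plane of these vectors. The numbers $b_i=b_{l_i}$ are the squared sides of a triangle in $\mathbb C$. Heron's formula gives $\Sigma^2\le4\sum_{i<i'}b_ib_{i'}$, where $\Sigma=\sum_ib_i$. On the plane, the matrix $\sum_ib_i\hat l_i\hat l_i^\top$ has trace $\Sigma$ and determinant $\frac34\sum_{i<i'}b_ib_{i'}\ge\frac3{16}\Sigma^2$. Its eigenvalues are thus at least $\Sigma/4$, and
\[ \sum_ib_i\bigl[4(\hat l_i\cdot v)^2-|\Pi v|^2\bigr]\ge0. \]
Now sum over all such triples. By (L2) and (L3), every $l$ belongs to the same positive number of them, and the mean of $\Pi$ over those is $\hat l\hat l^\top+(I-\hat l\hat l^\top)/(n-1)$. This yields \eqref{eq:symbol}.
\end{proof}

\subsection{The sharp estimate}

\begin{proof}[Proof of Theorem~\ref{thm:korn}]
We use the notation of Section~\ref{sect:harm}. Define on $\Omega$
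\[ w(x):=e^{2ik\cdot x}-1,\qquad b:=|w|^2,\qquad\rho:=vw,\qquad L:=8(n-1)(\tfrac12-A). \]
By \eqref{eq:symbol}, we must show that $K:=(n+2)\norm\rho^2-\norm w^2$ is nonnegative.

\paragraph{Step 1: three identities.}
If $x\sim y$, then $x-y\in\Omega$ and $|w(x)-w(y)|^2=b(x-y)$. Hence
\begin{equation}\label{eq:polar}
2\re\overline{w(x)}w(y)=b(x)+b(y)-b(x-y).
\end{equation}
The map $y\mapsto x-y$ permutes the neighbors of $x$. Averaging over $y$ gives $\re(\bar w\,Lw)=0$ at every point, and so
\begin{equation}\label{eq:id12}
\ip w{Lw}=0,\qquad\re\ip\rho{vLw}=0.
\end{equation}
Next fix $e\in\Omega$, and consider the pairs $x\sim y$ with $x-y=e$. Their midpoints lie in $e^\perp$ and have squared length $\frac34$. By (L2), the mean of $v(x)v(y)$ over these pairs is
\[ \frac{3(1-v(e)^2)}{4(n-1)}-\frac{v(e)^2}4=\frac{3-(n+2)v(e)^2}{4(n-1)}. \]
Multiply \eqref{eq:polar} by $v(x)v(y)$, average over all pairs, and use $Av=v/2$. We obtain
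\begin{equation}\label{eq:id3}
\ip\rho{L\rho}=3\norm w^2-(n+2)\norm\rho^2.
\end{equation}
From \eqref{eq:id12} and \eqref{eq:id3}, for every real $\theta$,
\begin{equation}\label{eq:cert}
\tfrac94K=\ip\rho{(n+2-\tfrac54L)\rho}+\re\ip\rho{vLw}+\ip w{(\tfrac32-\theta L)w}.
\end{equation}
We take $\theta=\frac1{25}$ for $n=8$ and $\theta=\frac3{200}$ for $n=24$.

\paragraph{Step 2: reduction to blocks of size two.}
Let $\mu_j$ be the eigenvalue of $L$ on $H_j$, and set $c_j=n+2-\frac54\mu_j$ and $d_j=\frac32-\theta\mu_j$. Write $w=\sum_jw_j$ with $w_j\in H_j$. By Lemma~\ref{lem:ladder}, $vw_j=p_{j+1}+q_{j-1}$ with $p_i,q_i\in H_i$; here $p_0=q_{m+1}=0$. The right-hand side of \eqref{eq:cert} is
\[ \sum_{i=0}^{m+1}\Bigl[c_i\norm{p_i+q_i}^2+\re\ip{p_i+q_i}{\mu_{i-1}p_i+\mu_{i+1}q_i}+d_i\norm{w_i}^2\Bigr]. \]
All $d_j$ are positive (Appendix~\ref{app}). We discard the terms $d_j\norm{w_j}^2$ with $j\ge m$ and apply \eqref{eq:ladder} to the others. Let $d_j'=d_j$ for $j<m$ and $d_j'=0$ for $j\ge m$. Then
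\[ \tfrac94K\ge\sum_{i=0}^{m+1}\Bigl[P_i\norm{p_i}^2+2O_i\re\ip{p_i}{q_i}+Q_i\norm{q_i}^2\Bigr], \]
where
\begin{equation}\label{eq:POQ}
\begin{aligned}
P_i&=c_i+\mu_{i-1}+(2i+n-2)d'_{i-1},\\
O_i&=c_i+\tfrac12(\mu_{i-1}+\mu_{i+1}),\\
Q_i&=c_i+\mu_{i+1}-(2i+n-2)d'_{i+1}.
\end{aligned}
\end{equation}
The values in Appendix~\ref{app} satisfy $P_i,Q_i\ge0$ and $P_iQ_i\ge O_i^2$. Hence $K\ge0$.

\paragraph{Step 3: optimality.}
Take $u(z)=\cos(k\cdot z)v$ with $k\perp v$, and let $k\to0$ through frequencies for which $u$ is periodic. By (L3), $\av_\Omega(k\cdot x)^2(v\cdot x)^2=\frac1{n+2}\av_\Omega(k\cdot x)^2$. The ratio of the two sides of the inequality therefore tends to $1$.
\end{proof}

\section{Local optimality of the lattices}\label{sect:local}

\begin{lemma}\label{lem:criterion}
The conclusion of Theorem~\ref{thm:local} holds for any cost for which the number $\tau=\tau_l$, $l\in R_4$, satisfies $\tau<1/(n+1)$ if $n=8,24$, or $\tau<1/9$ if $n=4$.
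\end{lemma}
\begin{proof}
We first bound the second variations. For $n=8,24$, Theorem~\ref{thm:korn} shows that $R_4$ contributes at least $a_l\frac{1-(n+1)\tau}{n+2}\norm{Du}^2$ to \eqref{eq:hessu}. For $n=4$, Lemma~\ref{lem:tri} gives the lower bound $a_l\frac{1-9\tau}{10}\norm{Du}^2$.

If $n=24$ and $l\in R_6$, then $|y|^2\le\frac12$ on $F_l$ by (L1), so $\tau_l\le\frac1{46}$. By Lemma~\ref{lem:tri}, this shell contributes a nonnegative amount, because
\[ \tfrac1{70}\bigl(\tfrac32+\tau_l\bigr)-\tau_l=\tfrac1{70}\bigl(\tfrac32-69\tau_l\bigr)\ge0. \]
All the brackets in \eqref{eq:hessS} are positive as well. The two second variations are thus at least $c\norm{Du}^2$ and $c\norm S^2$ for some $c>0$.

Since $R_4$ generates $\Lambda$, we have $|D_lu|\le C\delta_0|l|$ and $\av_z|D_lu|^2\le C|l|^2\norm{Du}^2$ for every $l\in\Lambda$. For small $\delta_0$, the cell of the site indexed by $z$ is therefore a translate of $V(Y_0+W(z))$, where
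\[ W_l(z)=(e^S-I)l+e^SD_lu(z). \]
The first term is constant in $z$ and the second has mean zero. When Lemma~\ref{lem:taylor} is averaged over $z$, the mixed terms vanish, and
\[ E_\phi(X_{S,u})=E_\phi(X_{S,0})+\av_z\mathcal Q\bigl((D_lu(z))_l\bigr)+o\bigl(\norm S^2+\norm{Du}^2\bigr) \]
as $\delta_0\to0$, uniformly in the period. Applying this to $(0,tu)$ identifies the middle term as one half of \eqref{eq:hessu}. By Lemma~\ref{lem:taylor} and Proposition~\ref{prop:hess}, $E_\phi(X_{S,0})-E_\phi(\Lambda)$ is one half of \eqref{eq:hessS}, up to $o(\norm S^2)$. It remains to take $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $l\in R_4$. The number $(n-1)\tau$ is the mean of $|y|^2$ on $F_l-l/2$ for the weight $\phi'(1+|y|^2)$, which is nonincreasing in $|y|$. Along a ray that leaves the facet at distance $r$, this mean is at most
\[ \int_0^rt^n\,dt\Big/\int_0^rt^{n-2}\,dt=\frac{n-1}{n+1}\,r^2. \]
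By (L1) we have $r\le1$. The inequality is strict for almost every ray, since $F_l$ is a polytope. Hence $\tau<1/(n+1)$.

For $n=4$, the facet is a regular octahedron of circumradius $1$, on which the unweighted mean of $|y|^2$ is $\frac3{10}$. A nonincreasing weight cannot raise this mean, so $\tau\le\frac1{10}$. Lemma~\ref{lem:criterion} applies in all three cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
We have $\bar s(\phi)=1+(n-1)\tau$, so the first statement is Lemma~\ref{lem:criterion}. If $n=8$ and $\tau>\frac19$, then \eqref{eq:hessS} is negative definite. For $\phi(s)=s^{p/2}$, the derivative of $\bar s$ in $p$ is a covariance of $|x|^2$ and $\log|x|$, and is positive. We have just seen that $\bar s<\frac{16}9$ at $p=2$. Finally, $\bar s\to\max_{F_l}|x|^2=2$ as $p\to\infty$.
\end{proof}

\section{Global optimality for small noise}\label{sect:global}

Let $n\in\{8,24\}$. For a periodic configuration $X$, sums and counts of sites $x$ are taken over one period. Inner sums over sites $y$ run over all of $X$. Let $m_r(x)$ be the volume of the part of the Voronoi cell of $x$ within distance $r$ of $x$, and let $m_r^0$ be its value for $\Lambda$. Then $M_r(X):=\sum_xm_r(x)$ is the volume covered by the balls of radius $r$. If $\cV=Nv_0$,
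\begin{equation}\label{eq:layer}
N\bigl(E_\phi(X)-E_\phi(\Lambda)\bigr)=\int_0^\infty\bigl(Nm_r^0-M_r(X)\bigr)\,d\phi(r^2).
\end{equation}
The integrand is nonnegative for $r\le1$ and for $r\ge\sqrt2$. We compare its other values with a single measure of disorder. The division into nearly perfect sites and defects follows a scheme familiar from crystallization proofs such as \cite{Theil}.

\subsection{Charts and strain}

A \emph{chart} at $x\in X$, of accuracy $t\le\frac1{10}$, consists of an isometric copy $\Lambda'\ni x$ of $\Lambda$ and a map $\iota\colon\Lambda'\cap\bar B(x,10)\to X$. We require that $\iota(x)=x$, that $|\iota(z)-z|\le t$ for all $z$, and that the image contain $X\cap\bar B(x,9)$. Let $\eps(x)$ be the smallest possible $t$, or $\frac1{10}$ if there is no chart. Define
\[ \cD(X):=\sum_x\eps(x)^2. \]
If $\cD(X)=0$, the copies attached to neighboring sites coincide, and $X$ is isometric to $\Lambda$.

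Let $\dev(x,y)$ be the distance from $|x-y|$ to the set of lengths of vectors of $\Lambda$. Fix $\eps_0<\frac1{10}$ so small that, in a chart of accuracy $\eps_0$, the length nearest to $|\iota(z)-\iota(z')|$ is always $|z-z'|$. A pair in such a chart is a \emph{bond}, written $x\sim y$, if this length is $2$. We then put $\delta_{xy}=|x-y|-2$.

\subsection{An estimate for all radii}

\begin{proposition}\label{prop:all}
There is $C$ such that $M_r(X)-Nm_r^0\le C\cD(X)$ whenever $\cV=Nv_0$ and $1\le r\le2$.
\end{proposition}
\begin{proof}
Let $G_0=\{x:\eps(x)\le\eps_0\}$ and $\Delta=\sum_{x\in G_0}\sum_{y\sim x}\delta_{xy}$. The number of sites outside $G_0$ is $O(\cD)$. For $x\in G_0$, an optimal chart gives the relative positions $y_l=l+O(\eps(x))$ of the nearby sites.

Formula \eqref{eq:grad} remains valid with the indicator of the ball $B_r$ in place of $\phi(|x|^2)$. Its right-hand side then differs from the value at $Y_0$ by $O(|Y-Y_0|)$, uniformly in $r$. Indeed, the facets change by sets of measure $O(|Y-Y_0|)$, and the measure of a hyperplane section of $B_r$ is Lipschitz in its distance from $0$. Since $F_l\cap B_r$ is symmetric about $l/2$,
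\begin{equation}\label{eq:first}
m_r(x)=m_r^0+\frac12\sum_{l\in\cN}|F_l\cap B_r|\,\bigl(|y_l|-|l|\bigr)+O(\eps(x)^2).
\end{equation}

For $n=24$, we express the terms with $l\in R_6$ through bonds. Take the $552$ vectors $a$ of (L4) and put $\bar a=a-l/2\in l^\perp$, so that $|\bar a|^2=\frac52$. If $\bar a'\ne\pm\bar a$, then $\bar a\pm\bar a'$ are nonzero lattice vectors, which forces $\bar a\cdot\bar a'=\pm\frac12$. Thus each $a$ is bonded to $275$ of the $a'$. By (L2), $\sum_{a'}(\bar a\cdot\bar a')\bar a'=60\bar a$. The mean of the bonded $\bar a'$ is therefore $\bar a/5$. For any displacement $u$, set $e(z,z')=(z-z')\cdot(u(z)-u(z'))$. Then
\[ \av_a\bigl[e(a,0)+e(a,l)\bigr]=2\av_a\bar a\cdot u(a)+\tfrac12e(l,0),\qquad\av_{a\sim a'}e(a,a')=\tfrac85\av_a\bar a\cdot u(a), \]
and hence
\[ e(l,0)=2\av_a\bigl[e(a,0)+e(a,l)\bigr]-\tfrac52\av_{a\sim a'}e(a,a'). \]
Up to $O(\eps(x)^2)$, this writes $|y_l|-|l|$ as a combination of the elongations of bonds within distance $3$ of $x$. The coefficients have positive sum.

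Sum over $x\in G_0$ and $l\in R_6$. If all sites within distance $3$ of a bond belong to $G_0$, the bond receives the same total coefficient as a bond of $\Lambda$. By (L2), this is a positive constant. Only $O(\cD)$ other bonds occur, because $G_0$ is $1$-separated. So the sum is a positive multiple of $\Delta$, up to $O(\cD)$.

In both dimensions, \eqref{eq:first} now gives
\[ M_r(X)-Nm_r^0=\gamma_r\Delta+O(\cD),\qquad0\le\gamma_r\le\gamma_2,\quad\gamma_2>0, \]
with $\gamma_r$ independent of $X$. At $r=2$ the left-hand side is at most $\cV-Nv_0=0$. Thus $\Delta\le C\cD$, and the claim follows for every $r$.
\end{proof}

\subsection{The volume of a near-packing}

We use the functions of \cite{Via,CKMRV}, rescaled to our normalization; see also \cite[Sect.~2]{BRR}. They provide a radial Schwartz function $f$ with
\[ f(0)=1,\qquad\hat f(0)=v_0,\qquad\hat f\ge0,\qquad f(r)\le0\ \text{ for }r\ge2. \]
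The zeros of $f$ in $[2,\infty)$ are exactly the lengths of the nonzero vectors of $\Lambda$. The zero at $2$ is simple and the others are double. Put $\nu=-f'(2)>0$.

\begin{lemma}\label{lem:defect}
There is $C_0$ with the following property. For each small $t>0$ there are $\eta\in(0,\frac1{10})$ and $c>0$ such that every $(2-\eta)$-separated periodic $X$, of any density, has a $\Gamma$-periodic subset $G\subset\{\eps\le t\}$ with
\[ \frac\cV{v_0}-N\ge\nu\sum_{x\in G}\sum_{y\sim x}\bigl(\delta_{xy}-C_0\delta_{xy}^2\bigr)+c\bigl(\cD(X)+\#(X\setminus G)\bigr). \]
\end{lemma}
\begin{proof}
\emph{Step 1: Poisson summation.} Choose a Schwartz function $\chi\ge0$ with $\chi(0)>0$ and $|\hat\chi|^2\le\hat f$, such that $\hat\chi$ is supported in a ball about $0$ containing no other point of $\Lambda^*$. A small multiple of the square of a suitable band-limited function will do. Let $h=\sum_{y\in X}\chi(\cdot-y)-\hat\chi(0)/v_0$. The formulas of Parseval and Poisson give
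\[ \int_{\R^n/\Gamma}h^2\le v_0\cV\Bigl(\frac N\cV-\frac1{v_0}\Bigr)^2+\frac1\cV\sum_{k\in\Gamma^*\setminus0}\hat f(k)\Bigl|\sum_xe^{2\pi ik\cdot x}\Bigr|^2=\sum_x\sum_yf(x-y)-2N+\frac\cV{v_0}. \]
Consequently
\begin{equation}\label{eq:lp}
\frac\cV{v_0}-N\ge\sum_x\Bigl[\int_{B(x,1/2)}h^2-\sum_{y\ne x}f(x-y)\Bigr].
\end{equation}
Let $g(x)\ge0$ be the bracket with $-f$ replaced by its positive part. The bracket itself is at least $g(x)-C\eta$.

\emph{Step 2: each defect has a definite cost.} We claim that there are $R,c_1,\eta_1>0$, depending on $t$, such that for $\eta\le\eta_1$ every site with $\eps>t$ is within distance $R$ of a site with $g\ge c_1$. We adapt the uniqueness argument of Cohn and Elkies \cite{CE}.

If the claim fails, translate the offending sites to $0$ and pass to a local limit. We obtain a $2$-separated set $X_\infty\ni0$ on which $g=0$. Its function $h$ vanishes on a ball. Being bounded and band-limited, $h$ is analytic and vanishes everywhere. So $X_\infty$ has density $1/v_0$.

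All distances in $X_\infty$ are zeros of $f$. Hence $X_\infty$ generates a lattice $\Lambda_\infty$ of full rank which is even, after division by $\sqrt2$ if $n=8$. The covolume of $\Lambda_\infty$ is at least $v_0$, and by the density of $X_\infty$ it equals $v_0$. Thus $\Lambda_\infty\setminus X_\infty$ has density zero, and $\Lambda_\infty$ is also $2$-separated. The uniqueness theorems for even unimodular lattices \cite[Ch.~12, 16]{CS} show that $\Lambda_\infty$ is isometric to $\Lambda$.

By Poisson summation, $\sum_{y\in\Lambda_\infty}\chi(\cdot-y)=\hat\chi(0)/v_0$. Since $h=0$ and $\chi\ge0$, no point of $\Lambda_\infty$ is missing from $X_\infty$. Then $\eps(0)\to0$ along the sequence, a contradiction.

Let $G$ be the set of sites at distance more than $R$ from $\{\eps>t\}$. A ball of radius $R$ contains boundedly many sites, so the claim gives $\sum_{x\notin G}g(x)\ge2c_2\,\#(X\setminus G)$ for some $c_2(t)>0$. For small $\eta$, the sites outside $G$ therefore contribute at least $c_2\,\#(X\setminus G)$ to \eqref{eq:lp}.

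\emph{Step 3: the remaining sites.} Let $x\in G$. For the bonds at $x$, use Taylor's formula for $f$ at $2$. For the other pairs, use the sign of $f$ and the order of its zeros. With $C_0$ and $c_3>0$ independent of $t$, the bracket in \eqref{eq:lp} is at least
\[ \nu\sum_{y\sim x}\bigl(\delta_{xy}-C_0\delta_{xy}^2\bigr)+c_3\sum_{|y-x|\le21}\dev(x,y)^2. \]
Near a spanning family of vectors, the Gram matrix determines the family up to an orthogonal map, with Lipschitz dependence. So $\eps(x)^2$ is at most a constant times the sum of $\dev^2$ over the pairs in the chart of $x$. This controls $\eps(x)^2$ whenever the whole chart lies in $G$. The number of other sites is at most $C\,\#(X\setminus G)$. Summing proves the lemma.
\end{proof}

\subsection{Radii close to the packing radius}

\begin{proposition}\label{prop:near}
There are $r_0\in(1,\sqrt2)$ and $c>0$ such that, whenever $\cV=Nv_0$ and $1<r\le r_0$,
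\[ Nm_r^0-M_r(X)\ge c\,(r^2-1)^{(n-1)/2}\,\cD(X). \]
\end{proposition}
\begin{proof}
Fix a small $t\le1/(4C_0)$, and take $\eta$ and $c$ from Lemma~\ref{lem:defect}. We assume $r^2-1\le t$ and $r<(2-\eta)/\sqrt3$.

Let $\ell(d)$ be the volume of the cap cut from $B_r$ by a hyperplane at distance $d/2$ from the center. The number $\pi_r:=-\ell'(2)$ is a fixed multiple of $(r^2-1)^{(n-1)/2}$, and
\[ \ell(2)\le2(r-1)\pi_r,\qquad-\ell'(2+\delta)=\pi_r\Bigl(1-\frac{\delta+\delta^2/4}{r^2-1}\Bigr)_+^{(n-1)/2}. \]
The last expression is at most $\pi_r(1-\frac\delta{2t})$ for $0\le\delta\le t$, and at least this for $-t\le\delta\le0$. Integrating,
\begin{equation}\label{eq:cap}
\ell(2+\delta)\ge\ell(2)-\pi_r(\delta-C_0\delta^2)\qquad(|\delta|\le t).
\end{equation}

Passing to a sublattice, we may assume that $\Gamma$ has minimal distance above $2$. Let $X'\subset X$ be a maximal $\Gamma$-periodic $(2-\eta)$-separated subset, with $N'$ sites per period. No three balls of radius $r$ centered in $X'$ have a common point. Hence, in $X'$,
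\[ m_r(x)=|B_r|-\sum_{y\ne x}\ell(|x-y|),\qquad\text{while}\qquad m_r^0=|B_r|-|R_4|\ell(2). \]
Let $G\subset X'$ be given by Lemma~\ref{lem:defect}. Use \eqref{eq:cap} for the bonds at sites of $G$, and $\ell\ge0$ for all other pairs. Since $\cV/v_0=N$, the lemma gives
\[ M_r(X')\le N'm_r^0+\frac{\pi_r}\nu(N-N')-\frac{c\pi_r}\nu\cD(X')+\Bigl(|R_4|\ell(2)-\frac{c\pi_r}\nu\Bigr)\#(X'\setminus G). \]
The last term is nonpositive when $r$ is close to $1$.

Each deleted site is within $2-\eta$ of $X'$. Restoring it adds at most $|B_r|-\omega$ to the covered volume, where $\omega>0$ is the volume common to two unit balls at distance $2-\eta$. Therefore
\[ Nm_r^0-M_r(X)\ge\Bigl(\omega-|R_4|\ell(2)-\frac{\pi_r}\nu\Bigr)(N-N')+\frac{c\pi_r}\nu\cD(X'). \]
The first coefficient tends to $\omega$ as $r\to1$. Finally, $\cD(X)\le\cD(X')+C(N-N')$, because a deleted site affects the charts of boundedly many sites of $X'$.
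\end{proof}

\subsection{Conclusion for the Gaussian channel}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Fix $r_1\in(1,r_0)$. By \eqref{eq:layer} and Propositions~\ref{prop:all} and~\ref{prop:near}, there are $c,C>0$ such that, for every cost,
\[ N\bigl(E_\phi(X)-E_\phi(\Lambda)\bigr)\ge\Bigl[c\bigl(\phi(r_0^2)-\phi(r_1^2)\bigr)-C\bigl(\phi(2)-\phi(r_0^2)\bigr)\Bigr]\cD(X). \]
For $\phi=\phi_\sigma$, the bracket is positive as soon as $e^{(r_0^2-r_1^2)/2\sigma^2}>1+C/c$. This proves the periodic statement, including the case of equality.

For a general $X$, let $X_R=X\cap[-R,R]^n$ have $N_R$ points. Define $R'$ by $(2R')^n=N_Rv_0$, so that $R'/R\to1$. Form $\tilde X=X_R+2R'\Z^n$, adding cosets if necessary so that there are exactly $N_R$. The probabilities of correct decoding of the points of $X_R$ have sum at most
\[ \int_{\R^n}\bigl|\phi_\sigma(d(\xi,X_R)^2)\bigr|\,d\xi. \]
The integral over $[-R',R']^n$ is at most $N_R(1-P_\sigma(\tilde X))\le N_R(1-P_\sigma(\Lambda))$. The rest is $o(R^n)$, because $d(\xi,X_R)\ge d(\xi,[-R,R]^n)$. Dividing by $N_R$ completes the proof.
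\end{proof}

\appendix

\section{Calculations for the Korn inequality}\label{app}

By \eqref{eq:rec} and $\operatorname{Tr}A=0$, the eigenvalues of $A$ are
\[ \tfrac1{56}(56,28,8,-2,-4)\qquad\text{and}\qquad\tfrac1{4600}(4600,2300,1000,350,76,-10,-20). \]
The tables follow from $\mu_i=8(n-1)(\frac12-\lambda_i)$ and \eqref{eq:POQ}. All decimals are exact. A dash marks a coefficient that multiplies $p_0=0$ or $q_{m+1}=0$.

For $n=8$, $m=3$ and $\theta=\frac1{25}$:
\[ \begin{array}{c|rrrrr}
i&0&1&2&3&4\\\hline
\mu_i&-28&0&20&30&32\\
c_i&45&10&-15&-27.5&-30\\
d_i&2.62&1.5&0.7&0.3&0.22\\\hline
P_i&\text{--}&2.96&0&0.9&0\\
O_i&\text{--}&6&0&-1.5&\text{--}\\
Q_i&36&24.4&15&4.5&\text{--}
\end{array} \]
For $n=24$, $m=5$ and $\theta=\frac3{200}$:
\[ \begin{array}{c|rrrrrrr}
i&0&1&2&3&4&5&6\\\hline
\mu_i&-92&0&52&78&88.96&92.4&92.8\\
c_i&141&26&-39&-71.5&-85.2&-89.5&-90\\
d_i&2.88&1.5&0.72&0.33&0.1656&0.114&0.108\\\hline
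P_i&\text{--}&3.12&0&0.66&2.7&4.7592&2.4\\
O_i&\text{--}&6&0&-1.02&0&1.38&\text{--}\\
Q_i&108&60.72&30.42&12.8232&7.2&3.3&\text{--}
\end{array} \]

\end{document}
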